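\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[linesnumbered,ruled,vlined,algosection]{algorithm2e}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\defeq}{\stackrel{\mathrm{def}}{=}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\vec{1}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ninf}[1]{\lVert#1\rVert_\infty}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Z}{\mathcal{Z}}

\title{Near-Linear Time Equilibria for CES Economies with Substitutes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the computation of Arrow--Debreu equilibria when preferences and technologies
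are built from constant elasticity of substitution (CES) functions with elasticities in
$[1,\sigma]$. The functions may be nested arbitrarily, and production may contain cycles.
We reduce the computation of an $\varepsilon$-equilibrium with $n$ endowed goods to
$O(\sigma\log(n\sigma/\varepsilon))$ Cobb--Douglas economies, and we implement the
reduction in $\tilde O(\sigma m)$ time on inputs of size $m$. For bounded elasticities this
is a near-linear time, high-accuracy algorithm. Earlier high-accuracy algorithms, based on
convex programming or ascending prices, were only known to run in polynomial time, even
without production or nesting.
\end{abstract}

\section{Introduction}

In the \emph{market equilibrium} problem of Arrow and Debreu~\cite{AD54}, households sell
their endowments and buy their favorite affordable bundles, firms maximize profit, and we
seek prices at which demand meets supply. Quantitative work in trade and macroeconomics
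usually specifies such an economy by a network of \emph{constant elasticity of substitution
(CES)} functions~\cite{EK02,CP15,BF19}, and this is the model we consider.

A \emph{CES economy} has a set $V=F\cup G$ of $d$ goods. The $n$ goods in $F$ are
\emph{factors}: one unit of each is owned by the households, and they cannot be produced.
Each good $v\in G$ is produced under constant returns to scale, and at prices
$P\in\R^V_{>0}$ one unit of it costs
\[
  C_v(P)\defeq e^{t_v}\Big(\sum_{k\in V}a_{vk}P_k^{1-\sigma_v}\Big)^{1/(1-\sigma_v)} .
\]
Here $t_v\in\R$, $a_v$ is a probability vector, and $\sigma_v$ is the \emph{elasticity of
substitution}. The case $\sigma_v=1$ is the \emph{Cobb--Douglas} cost
$e^{t_v}\prod_kP_k^{a_{vk}}$. Each household spends its income on one produced good, whose
technology serves as its utility function. We write $\Omega_{jv}$ for the fraction of factor
$j$ owned by the consumers of $v$, and $m$ for the number of nonzero entries of $a$ and
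$\Omega$. An exchange economy with CES or nested CES utilities is the special case with one
produced good for each nest.

Prices \emph{break even} if $P_v=C_v(P)$ for all $v\in G$. We assume that every produced
good uses some factor, directly or indirectly, and that break-even prices exist when all
factors cost $1$. Both assumptions hold automatically if the production network is acyclic.
Factor prices $p\in\R^F_{>0}$ then determine the break-even prices, the purchases of all
households and firms, and the outputs that clear the markets in $G$
(Lemma~\ref{lem:network}). We call $p$ an \emph{$\varepsilon$-equilibrium} if the resulting
demand for every factor is at most $1+\varepsilon$.\footnote{This is the strong notion of
approximation, in which all agents optimize exactly. As all income is spent, the unsold
factors are worth at most an $\varepsilon$ fraction of total income.}
We want \emph{high accuracy}, that is, running time poly-logarithmic in $1/\varepsilon$.

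We focus on \emph{substitutes}, meaning that $1\le\sigma_v\le\sigma$ for all $v$. Some lower
bound on the elasticities is needed, since CES exchange economies with any fixed rational
elasticity below $1/2$ are PPAD-hard~\cite{CPY17}. For substitutes, polynomial-time
algorithms have been known for twenty years. Without nesting or production, demand satisfies
\emph{weak gross substitutability}, and high accuracy can be reached by the ellipsoid
method~\cite{CPV05} or by ascending prices~\cite{BGH19}. Nesting destroys this
property,\footnote{Take a CES utility with elasticity above $1$ in $\sqrt{x_1x_2}$ and
$x_3$. At fixed income, raising the price of good $1$ lowers the demand for good $2$.}
and the polynomial-time algorithm of Jain and Varadarajan~\cite{JV06} for CES production
economies solves a convex program.

Much faster algorithms are available in two special cases. A Cobb--Douglas economy is a
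linear system~\cite{Eav85}, which directed Laplacian solvers handle in near-linear
time~\cite{CKKPPRS18}. In \emph{Fisher markets}, where incomes do not depend on prices,
simple dynamics converge geometrically for CES substitutes~\cite{CF08,Zha11,CCD13}. To our
knowledge, no near-linear time, high-accuracy algorithm was known once both incomes and
spending shares respond to prices. This leads to the question: \emph{is an Arrow--Debreu
economy with CES substitutes essentially as easy to solve as a Cobb--Douglas economy?}

\paragraph{Our Results.}
We prove that it is, up to a factor of $\sigma$ and logarithms. Our bound for general
networks involves a \emph{condition number} $\kappa\ge 4n/\varepsilon$, defined in
\eqref{eq:kappa}, which bounds the range of break-even prices and the ratio of total sales to
final demand.

\begin{theorem}\label{thm:main}
Given a CES economy with elasticities in $[1,\sigma]$, an accuracy $\varepsilon\in(0,1)$, and
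a condition number $\kappa$, an $\varepsilon$-equilibrium can be computed
\begin{enumerate}
\item with high probability in $\sigma m\cdot\polylog(m\sigma\kappa)$ time, and
\item deterministically in $\sigma\cdot\polylog(m\sigma\kappa)$ parallel depth and
$\sigma d^3\cdot\polylog(m\sigma\kappa)$ work.
\end{enumerate}
For acyclic networks, and in particular for all nested CES exchange economies, the time in
the first item is $\sigma m\cdot\polylog(m\sigma/\varepsilon)$, regardless of the coefficients.
\end{theorem}

The algorithm freezes all spending shares at the current prices, solves the resulting
Cobb--Douglas economy, and moves the log-prices a $1/\sigma$ fraction of the way toward that
solution. We show that each such step multiplies a convex potential by at most $1-1/\sigma$,
from any starting point and on any network. When production has cycles, the shares are
themselves defined by a nonlinear system, whose solution we track by path following. These
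two parts give the following reduction.

\begin{theorem}[Informal; see Theorems~\ref{thm:outer} and~\ref{thm:reduction}]
An $\varepsilon$-equilibrium can be found by approximately solving
$O(\sigma\log(n\sigma/\varepsilon))$ Cobb--Douglas economies. Constructing and solving all of
them takes $O(\sigma\log^2(\sigma\kappa))$ row or column diagonally dominant linear systems,
each with $O(m)$ nonzero entries and accuracy $1/\poly(\sigma\kappa)$.
\end{theorem}

\paragraph{Additional Related Work.}
We mention three lines of work that bear directly on our results.

\paragraph*{\normalfont\itshape Price Adjustment.}
Under weak gross substitutability, discrete t\^atonnement~\cite{CMV05} and auction
algorithms~\cite{GHV19} take time polynomial in $1/\varepsilon$. Cao and Wang~\cite{CW26}
recently proved geometric convergence of a multiplicative t\^atonnement for CES exchange
economies with a common elasticity and strictly positive tastes. Their rate is expressed
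through Birkhoff contraction coefficients of the data and can be arbitrarily close to $1$.

\paragraph*{\normalfont\itshape Proportional Response.}
Zhang~\cite{Zha11} proved geometric convergence of proportional response in CES Fisher
markets by measuring relative entropy to the equilibrium. Potentials weighted by equilibrium
spending also show that lazy versions of these dynamics converge in exchange
markets~\cite{BDR21,CCT25}, though without a geometric rate. Our potential uses the same kind
of weighting.

\paragraph*{\normalfont\itshape Directed Laplacians and $M$-Matrices.}
Stationary distributions and linear systems in nonsymmetric $M$-matrices can be computed in
near-linear time~\cite{CKPPSV16,CKKPPRS18,AJSS19,PS22}. Liu, Sidford, and Tu~\cite{LST26}
solve the nonlinear problem of scaling a symmetric $M$-matrix with poly-logarithmically many
Newton steps. They measure centrality in $\ell_\infty$ and control it through the row sums of
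a nonnegative inverse. We use this technique in Section~\ref{sec:path}.

\paragraph{Preliminaries.}
Products, absolute values, $\exp$, $\log$, and inequalities act on vectors entry-wise. We
write $\one_F$ for the indicator vector of $F$, and $\ninf{Q}$ for the largest absolute row
sum of a matrix $Q$. Arithmetic operations, $\exp$, and $\log$ have unit cost, and
$\tilde O(\cdot)$ hides factors poly-logarithmic in $m\sigma\kappa$. We may assume
$\sigma\ge2$, and we set
\[
  s\defeq\sigma-1,\qquad s_v\defeq\sigma_v-1,\qquad \gamma\defeq\varepsilon/4,\qquad
  L\defeq\log(n/\gamma),\qquad \Z\defeq[-L,0]^F .
\]
We work with log-prices $\pi\in\R^V$ and log factor prices $z\in\R^F$. Define
$T^z:\R^V\to\R^V$ by $T^z_v(\pi)\defeq\log C_v(e^\pi)$ for $v\in G$ and $T^z_j(\pi)\defeq z_j$
for $j\in F$. Its Jacobian $B(\pi)$ has zero rows on $F$. Its rows on $G$ are the \emph{cost
shares}
\[
  B_{vk}(\pi)=\frac{a_{vk}e^{-s_v\pi_k}}{\sum_{l}a_{vl}e^{-s_v\pi_l}} .
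\]
By Shephard's lemma, firm $v$ spends a fraction $B_{vk}(\pi)$ of its costs on input $k$. We
let $\pi(z)$ denote the fixed point of $T^z$, which is the vector of break-even log-prices. A
\emph{condition number} is any $\kappa$ such that
\begin{equation}\label{eq:kappa}
  \ninf{\pi(z)}\le\log\kappa\quad\text{and}\quad
  \ninf{(I-B_{GG}(\pi(z)))^{-1}}\le\kappa\qquad\text{for all }z\in\Z .
\end{equation}
Taking $z=-L\one$ shows that $\kappa\ge n/\gamma\ge4$. Appendix~\ref{app:kappa} gives
explicit values of $\kappa$.

A nonnegative matrix is \emph{substochastic} if its row sums are at most $1$. We repeatedly
use the following standard lemma (compare \cite[Lemma~1.4]{LST26}).

\begin{lemma}\label{lem:inverse}
Let $Q$ be a square substochastic matrix. For $\mu>0$, the matrix $J=(1+\mu)I-Q$ satisfies
$J^{-1}\ge0$ and $\ninf{J^{-1}}\le1/\mu$. If every index has a path in the support of $Q$ to a
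row with sum less than $1$, then $(I-Q)^{-1}$ also exists and is nonnegative.
\end{lemma}
\begin{proof}
In both cases the Neumann series converges and has nonnegative terms. Applying $J^{-1}$ to
$J\one\ge\mu\one$ gives the bound on the norm.
\end{proof}

Let $\T(m,K)\ge m$ and $\D(m,K)\ge\log m$ denote the time and depth of a solver for the
following task. The input is a $d\times d$ substochastic $Q$ with at most $m$ nonzero entries
and $\ninf{(I-Q)^{-1}}\le K$, a choice of $M\in\{I-Q,\,I-Q^\top\}$, and a vector $b$. The
output is a vector $x$ with $\norm{Mx-b}_1\le\ninf b/K$.

\begin{fact}[{\cite[Theorem~2]{AJSS19}, using the solver of \cite{CKKPPRS18}}]\label{fact:solver}
There is a randomized solver with $\T(m,K)=m\cdot\polylog(mK)$.\footnote{The cited theorem
bounds the expected $\ell_2$-residual, and it needs both the $\ell_1$- and the
$\ell_\infty$-norm of the inverse to be bounded. Changing norms costs $\poly(d)$ inside the
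logarithms. The residual can be checked, so repetition makes the failure probability
$1/\poly(mK)$.}
\end{fact}

\section{Technical Overview}\label{sec:overview}

We outline the argument here, ignoring regularization and numerical error.

\paragraph{Equilibria as Stationary Distributions.}
Follow a dollar earned by factor $j$. Its owners spend it on produced goods, and it passes
from firm to firm until it is paid to a factor $k$. This defines a row-stochastic matrix
$S(z)$, and $p$ is an equilibrium exactly when $p=S(\log p)^\top p$. In a Cobb--Douglas
economy $S$ is constant, so the equilibrium is a stationary distribution. Even then,
adjusting prices in proportion to demand is the power method, whose speed depends on the
mixing time. We therefore use the stationary distribution $p(z)$ of $S(z)$ as our primitive.

\paragraph{Our Approach.}
We iterate $z\gets(1-\frac1\sigma)z+\frac1\sigma\log p(z)$. The difficulty is that $p(z)$ can
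be very sensitive to $z$, because a small bias in the shares accumulates along a long chain
of traders. This makes a dimension-free analysis in a fixed norm on prices hard to come by.
We instead look at $c_j(z)$, the average log-price of the goods consumed by the owners of
factor $j$. With elasticities in $[1,\sigma]$, its change lies between a CES price index and a
Cobb--Douglas price index, both computed from the current shares:
\begin{equation}\label{eq:sandwich}
  -\frac1s\log\big(S(z)e^{-su}\big)\;\le\;c(z+u)-c(z)\;\le\;S(z)u
  \qquad\text{for all }z,u\in\R^F .
\end{equation}
The left side is the index of Lloyd~\cite{Llo75}. The right inequality is, in terms of costs,
the ``super Cobb--Douglas'' condition that Mas-Colell~\cite{Mas91} used to study uniqueness.
Unlike gross substitutability, both inequalities survive nesting and cycles.

\paragraph{The Key Observation.}
Let $p^*=e^{z^*}$ be an equilibrium with $\one^\top p^*=1$. By the right inequality, the
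function $\Phi(z)=p^{*\top}(z-c(z))+\text{const}$ is convex and is minimized at $z^*$. The
algorithm cannot evaluate $\Phi$ or its gradient. Consider, however, the error
$u=\log p(z)-z^*$ of the Cobb--Douglas solution. The left inequality, Jensen's inequality, and
stationarity give
\[
  s\big(\Phi(z+u/s)-\Phi(z)\big)\le\log\big(p(z)^\top S(z)e^{-u}\big)
  =\log\big(p(z)^\top e^{-u}\big)=\log\big(\one^\top p^*\big)=0 .
\]
So adding $u/s$ to $z$ does not increase the potential, however large $u$ is. The next
iterate is a convex combination of $z+u/s$ and $z^*$ with weight $1/\sigma$ on $z^*$. Hence the
gap to the minimum shrinks by a factor $1-1/\sigma$.

\paragraph{Tracking Break-Even Prices.}
To obtain the shares we must solve $\pi=T^z(\pi)$. Iterating $T^z$ is slow when supply chains
are long, so we use Newton's method. Its Jacobian $J$ is a nonsymmetric $M$-matrix whose
inverse may have norm as large as $\kappa$, and the usual error bound would force very short
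steps. However, the second-order error of a step $h$ at firm $v$ is a \emph{variance} of $h$
over the inputs of $v$. Applying $J^{-1}$ adds these variances along a random supply chain,
and the total is controlled by the squared size of the step, whatever the length of the
chain. Estimates of this type are known for Markov decision processes~\cite{AMK13} and for
quadratic backward stochastic equations~\cite{Tev08}. Here they give Newton's method a region
of convergence of radius $\Omega(1/\sigma)$.

\paragraph{Limitations of Our Approach.}
Our running time is linear in $\sigma$, so it gives no high-accuracy guarantee for linear
utilities ($\sigma=\infty$). CES exchange economies with elasticities in $[1/2,1)$ are also
solvable in polynomial time~\cite{CMPV05}, but there $\Phi$ need not be convex, and we leave
near-linear time open. Finally, the two items of Theorem~\ref{thm:main} use different linear
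system solvers. Any solver with both near-linear work and poly-logarithmic depth would give
the two bounds simultaneously.

\section{Efficient Equilibrium Computation}\label{sec:main}

Section~\ref{sec:outer} analyzes the iteration for any demand satisfying
\eqref{eq:sandwich}, and Section~\ref{sec:network} proves \eqref{eq:sandwich} for CES
economies. Section~\ref{sec:path} implements the iteration with linear system solves and
proves Theorem~\ref{thm:main}.

\subsection{Iterated Cobb--Douglas Algorithm}\label{sec:outer}

A \emph{$\sigma$-substitutable system} is a map $c:\R^F\to\R^F$ together with row-stochastic
matrices $S(z)$, continuous in $z$, such that \eqref{eq:sandwich} holds. We seek $p>0$ with
$S(\log p)^\top p\le(1+\varepsilon)p$.

To keep prices bounded, we redirect a fraction $\gamma$ of all spending uniformly:
\[
  \bar c(z)\defeq(1-\gamma)c(z)+\frac\gamma n\one\one^\top z,\qquad
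  \bar S(z)\defeq(1-\gamma)S(z)+\frac\gamma n\one\one^\top .
\]
The pair $(\bar c,\bar S)$ again satisfies \eqref{eq:sandwich}, by convexity of $-\log$. The
stationary distribution of $\bar S(z)$ is
\begin{equation}\label{eq:pagerank}
  p(z)\defeq\frac\gamma n\big(I-(1-\gamma)S(z)^\top\big)^{-1}\one .
\end{equation}
Its entries lie in $[\gamma/n,1]$, so $\log p(z)\in\Z$. Algorithm~\ref{alg:outer} accesses the
economy only through approximations of this vector.

\begin{algorithm}[h]
\caption{\textsc{IteratedCobbDouglas}$(\varepsilon)$}\label{alg:outer}
\KwIn{A $\sigma$-substitutable system and an accuracy $\varepsilon\in(0,1)$.}
\KwOut{A vector $p>0$ with $S(\log p)^\top p\le(1+\varepsilon)p$.}
$\xi\gets\gamma^4/(16\sigma n^2)$, $\delta\gets\xi^3/2$,
$N\gets\lceil\sigma\log(2L/\delta)\rceil$, and $z_0\gets\vec0$\;
\For{$i=0,1,\dots,N$}{
  Compute $y_i\in\Z$ with $\ninf{y_i-\log p(z_i)}\le\delta$\;\label{line:query}
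  $z_{i+1}\gets(1-1/\sigma)z_i+y_i/\sigma$\;
}
\Return{$e^{y_N}$}
\end{algorithm}

The map $z\mapsto\log p(z)$ is a continuous self-map of $\Z$, so it has a fixed point $z^*$ by
Brouwer's theorem. Let $p^*\defeq e^{z^*}=p(z^*)$, and define
\[
  \Phi(z)\defeq p^{*\top}\big[(z-z^*)-(\bar c(z)-\bar c(z^*))\big].
\]
We first record how \eqref{eq:sandwich} constrains this potential.

\begin{lemma}\label{lem:potential}
The function $\Phi$ is convex, and $0\le\Phi(z)\le2\ninf{z-z^*}$ for all $z$. Moreover, for
all $z,u\in\R^F$,
\begin{equation}\label{eq:descent}
  \Phi(z+u/s)\le\Phi(z)+\frac1s\,p^{*\top}\big[u+\log\big(\bar S(z)e^{-u}\big)\big].
\end{equation}
\end{lemma}
\begin{proof}
By the right inequality in \eqref{eq:sandwich}, each $\bar c_j$ has a supergradient at every
point. Hence $\bar c_j$ is concave and $\Phi$ is convex. The same inequality at $z^*$ gives
$\Phi(z)\ge p^{*\top}(I-\bar S(z^*))(z-z^*)=0$. The left inequality gives
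$\bar c(z)-\bar c(z^*)\ge-\ninf{z-z^*}\one$, which implies the upper bound. Applied with
increment $u/s$, it gives \eqref{eq:descent}.
\end{proof}

The next lemma is the contraction from Section~\ref{sec:overview}, now allowing for error.

\begin{lemma}\label{lem:contraction}
If $\ninf{y-\log p(z)}\le\delta$ and $z'=(1-1/\sigma)z+y/\sigma$, then
\[
  \Phi(z')\le\Big(1-\frac1\sigma\Big)\Phi(z)+\frac{2\delta}\sigma .
\]
\end{lemma}
\begin{proof}
Let $u\defeq y-z^*$, so that $p^*e^u=e^y$. Since $p^*$ is a probability vector, Jensen's
inequality gives
\[
  p^{*\top}\big[u+\log\big(\bar S(z)e^{-u}\big)\big]
  \le\log\sum_{j}p^*_je^{u_j}\big(\bar S(z)e^{-u}\big)_j
  =\log\big((e^y)^\top\bar S(z)e^{-u}\big).
\]
We have $e^y\le e^\delta p(z)\le e^{2\delta}e^y$ and $p(z)^\top\bar S(z)=p(z)^\top$. Therefore
\[
  (e^y)^\top\bar S(z)e^{-u}\le e^\delta p(z)^\top e^{-u}
  \le e^{2\delta}(e^y)^\top e^{-u}=e^{2\delta}\,\one^\top p^*=e^{2\delta}.
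\]
By \eqref{eq:descent}, $\Phi(z+u/s)\le\Phi(z)+2\delta/s$. Finally,
$z'=\frac s\sigma(z+u/s)+\frac1\sigma z^*$, so the lemma follows from convexity and
$\Phi(z^*)=0$.
\end{proof}

A small potential need not place $z$ near $z^*$. It does, however, force the shares at $z$ to
be nearly in balance with $p^*$.

\begin{lemma}\label{lem:small}
For every $z$,
\[
  \norm{\bar S(z)^\top p^*-p^*}_1\le\sqrt{2s\Phi(z)}\qquad\text{and}\qquad
  \ninf{\log p(z)-z^*}\le\frac n{\gamma^2}\sqrt{2s\Phi(z)} .
\]
\end{lemma}
\begin{proof}
Let $g\defeq\bar S(z)^\top p^*-p^*$ and $u\defeq\norm g_1\operatorname{sign}(g)$. Hoeffding's
lemma, applied to each row of $\bar S(z)$, gives
$\log(\bar S(z)e^{-u})\le-\bar S(z)u+\frac12\norm g_1^2\one$. By Lemma~\ref{lem:potential},
\[
  0\le s\Phi(z+u/s)\le s\Phi(z)-g^\top u+\tfrac12\norm g_1^2=s\Phi(z)-\tfrac12\norm g_1^2 ,
\]
which is the first bound. The entries of $p(z)-p^*$ sum to zero, so
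\[
  p(z)-p^*=\bar S(z)^\top(p(z)-p^*)+g=(1-\gamma)S(z)^\top(p(z)-p^*)+g .
\]
Thus $\norm{p(z)-p^*}_1\le\norm g_1/\gamma$. The second bound follows because $\log$ is
$(n/\gamma)$-Lipschitz on $[\gamma/n,1]$.
\end{proof}

\begin{theorem}\label{thm:outer}
For every $\sigma$-substitutable system and every $\varepsilon\in(0,1)$,
Algorithm~\ref{alg:outer} makes $O(\sigma\log(n\sigma/\varepsilon))$ iterations and returns
$p>0$ with $S(\log p)^\top p\le(1+\varepsilon)p$.
\end{theorem}
\begin{proof}
The iteration count follows from the choice of $N$. By Lemma~\ref{lem:potential} we have
$\Phi(z_0)\le2L$, so Lemma~\ref{lem:contraction} gives
$\Phi(z_N)\le2Le^{-N/\sigma}+2\delta\le3\delta$. Let $y\defeq y_N$. Using
Lemma~\ref{lem:small} and $\sigma n^2/\gamma^4=1/(16\xi)$, we get
\[
  \ninf{y-z^*}\le\delta+\frac n{\gamma^2}\sqrt{6\sigma\delta}
  =\frac{\xi^3}2+\frac{\sqrt3}4\,\xi\le\xi .
\]
Hence $\Phi(y)\le2\xi$. Applying Lemma~\ref{lem:small} at $y$ now gives
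$\norm{\bar S(y)^\top p^*-p^*}_1\le\sqrt{4\sigma\xi}=\gamma^2/(2n)$. Since
$p^*\ge(\gamma/n)\one$, it follows that $\bar S(y)^\top p^*\le(1+\gamma/2)p^*$. We also have
$(1-\gamma)S(y)\le\bar S(y)$ entry-wise, $2\xi\le\gamma/2$, and $\gamma\le1/4$. Therefore
\[
  S(y)^\top e^y\le\frac{e^{2\xi}(1+\gamma/2)}{1-\gamma}\,e^y
  \le\frac{e^y}{(1-\gamma)^2}\le(1+4\gamma)e^y=(1+\varepsilon)e^y. \qedhere
\]
\end{proof}

\subsection{CES Economies Are Substitutable}\label{sec:network}

Fix $v\in G$ and $\pi,h\in\R^V$, and let $B=B(\pi)$. The difference $T^z_v(\pi+h)-T^z_v(\pi)$
equals $-\frac1{s_v}\log(Be^{-s_vh})_v$ if $s_v>0$, and $(Bh)_v$ if $s_v=0$. Since
$0\le s_v\le s$, the power mean inequality gives
\begin{equation}\label{eq:firm}
  -\frac1s\log\big(Be^{-sh}\big)_v\le T^z_v(\pi+h)-T^z_v(\pi)\le(Bh)_v .
\end{equation}
In particular, $T^z$ is $1$-Lipschitz in $\ell_\infty$.

We now pass from one firm to the whole network. Every produced good uses some factor, so
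$(I-B_{GG})^{-1}\ge0$ by Lemma~\ref{lem:inverse}. The matrix
$R(\pi)\defeq(I-B_{GG})^{-1}B_{GF}$ is therefore nonnegative. It is row-stochastic because
$B_{GF}\one=(I-B_{GG})\one$.

\begin{lemma}\label{lem:network}
For each $z\in\R^F$, the map $T^z$ has a unique fixed point $\pi(z)$, and $z\mapsto\pi(z)$ is
$1$-Lipschitz in $\ell_\infty$. The maps $c(z)\defeq\Omega\,\pi_G(z)$ and
$S(z)\defeq\Omega\,R(\pi(z))$ form a $\sigma$-substitutable system. Factor prices $p$ are an
$\varepsilon$-equilibrium if and only if $S(\log p)^\top p\le(1+\varepsilon)p$.
\end{lemma}
\begin{proof}
By assumption, $T^{\vec0}$ has a fixed point $\pi^\circ$. By \eqref{eq:firm}, $T^z$ maps the
cube $\{\pi:\ninf{\pi-\pi^\circ}\le\ninf z\}$ into itself, so it has a fixed point as well.

Let $\pi$ and $\pi+h$ be any fixed points of $T^z$ and $T^{z+u}$, and write $B=B(\pi)$ and
$R=R(\pi)$. Then $h_F=u$, and \eqref{eq:firm} says that
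\[
  h_G\le B_{GG}h_G+B_{GF}u\qquad\text{and}\qquad
  e^{-sh_G}\le B_{GG}e^{-sh_G}+B_{GF}e^{-su}.
\]
Rearranging and applying $(I-B_{GG})^{-1}\ge0$ yields
\[
  -\frac1s\log\big(Re^{-su}\big)\le h_G\le Ru .
\]
Thus $\ninf h\le\ninf u$. This proves uniqueness and the Lipschitz bound, and so $S$ is
continuous. Multiplying the last display by the row-stochastic matrix $\Omega$ and using
convexity of $-\log$ gives \eqref{eq:sandwich}.

At factor prices $p=e^z$, households spend $\Omega^\top p$ on produced goods. Firms break even,
so these markets clear exactly when the revenues $x$ satisfy $x=\Omega^\top p+B_{GG}^\top x$.
The spending on factors is then $B_{GF}^\top x=S(z)^\top p$. Dividing by $p$ gives the demand.
\end{proof}

\subsection{\texorpdfstring{$\ell_\infty$}{L-infinity}-Path Following for Break-Even Prices}\label{sec:path}

It remains to implement Line~\ref{line:query} of Algorithm~\ref{alg:outer}, for which we need
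$\pi(z_i)$. We use Browder's regularization of a nonexpansive map~\cite{Bro67}. For $\mu>0$,
define the residual and its Jacobian by
\[
  r_{\mu,z}(\pi)\defeq(1+\mu)\pi-T^z(\pi)\qquad\text{and}\qquad
  J_\mu(\pi)\defeq(1+\mu)I-B(\pi).
\]
As in \cite{LST26}, we decrease $\mu$ geometrically and take one Newton step after each
change. Our measure of \emph{centrality} is
\[
  \Delta_{\mu,z}(\pi)\defeq\big\lVert J_\mu(\pi)^{-1}\,|r_{\mu,z}(\pi)|\,\big\rVert_\infty ,
\]
and $\pi$ is \emph{centered} for $(\mu,z)$ if $\Delta_{\mu,z}(\pi)\le1/(64s)$. By
Lemma~\ref{lem:inverse}, the Newton step has $\ell_\infty$-norm at most $\Delta_{\mu,z}(\pi)$.
Since $\ninf{J_\mu(\pi)}\le2+\mu$, we also have
\begin{equation}\label{eq:residual}
  \ninf{r_{\mu,z}(\pi)}\le(2+\mu)\Delta_{\mu,z}(\pi).
\end{equation}

For $x\in\R^V$, let $\Gamma_\pi(x)$ be the vector with entries
$\sum_kB_{vk}(\pi)(x_k-x_v)^2$. Expanding the square shows that, for all $\mu\ge0$,
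\begin{equation}\label{eq:product}
  2x\cdot J_\mu(\pi)x-J_\mu(\pi)(x^2)=\Gamma_\pi(x)+\mu x^2+\one_F\cdot x^2 .
\end{equation}
With this identity we can bound the error of a Newton step without paying for
$\ninf{J_\mu^{-1}}$.

\begin{lemma}\label{lem:newton}
Let $\mu>0$ and $\eta\ge0$. Suppose that $\alpha\defeq\Delta_{\mu,z}(\pi)+\eta\le1/(16s)$ and
$\ninf{J_\mu(\pi)h-r_{\mu,z}(\pi)}\le\mu\eta$. Then
\[
  \Delta_{\mu,z}(\pi-h)\le\eta+3s\alpha^2 .
\]
\end{lemma}
\begin{proof}
Write $r,B,J,\Gamma$ for the quantities at $\pi$, and $r',B',J',\Gamma'$ for those at $\pi-h$.
Let $f\defeq J^{-1}|Jh|$. By Lemma~\ref{lem:inverse}, $|h|\le f\le\alpha\one$.

We first bound the change in the shares. For $\tau\in[0,1]$ let $B^\tau\defeq B(\pi-\tau h)$, so
that for $v\in G$,
\[
  B^\tau_{vk}=\frac{B_{vk}e^{\tau s_vh_k}}{\sum_lB_{vl}e^{\tau s_vh_l}} .
\]
As $2s\alpha\le1/8$, we have $B/\theta\le B^\tau\le\theta B$ entry-wise, where
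$\theta\defeq e^{1/8}$. The derivative of $(B^\tau x)_v$ in $\tau$ is $s_v$ times the covariance
of $h$ and $x$ under row $v$ of $B^\tau$. The variance of $x$ under this row is at most
$\sum_kB^\tau_{vk}(x_k-x_v)^2\le\theta\,\Gamma(x)_v$. By Cauchy--Schwarz,
\begin{equation}\label{eq:shares}
  |(B^\tau-B)x|\le\tau s\theta\sqrt{\Gamma(h)\,\Gamma(x)} .
\end{equation}
It follows that
\begin{equation}\label{eq:second}
  r'=(r-Jh)+w,\qquad\text{where}\quad w\defeq\int_0^1(B^\tau-B)h\,d\tau
  \quad\text{satisfies}\quad|w|\le\frac{s\theta}2\,\Gamma(h).
\end{equation}

To bound $J'^{-1}|w|$, consider $\psi\defeq4\alpha f-f^2-h^2$, which satisfies
$\psi\le3\alpha^2\one$. Applying \eqref{eq:product} at $\pi-h$ to $f$ and to $h$ gives
\[
  J'\psi\ge(4\alpha\one-2f)\cdot J'f-2h\cdot J'h+\Gamma'(f)+\Gamma'(h).
\]
Substitute $J'=J-(B'-B)$ on the right. The terms containing $J$ add up to
\[
  (4\alpha\one-2f)\cdot|Jh|-2h\cdot Jh\ge(4\alpha\one-2f-2|h|)\cdot|Jh|\ge\vec0 .
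\]
By \eqref{eq:shares}, the terms containing $B'-B$ have total absolute value at most
\[
  4\alpha s\theta\sqrt{\Gamma(h)\,\Gamma(f)}+2\alpha s\theta\,\Gamma(h)
  \le4\alpha s\theta\big(\Gamma(f)+\Gamma(h)\big)\le\frac\theta4\big(\Gamma(f)+\Gamma(h)\big).
\]
Since $\Gamma'\ge\Gamma/\theta$ and $\theta^2\le4/3$, we obtain
\[
  J'\psi\ge\Big(\frac1\theta-\frac\theta4\Big)\big(\Gamma(f)+\Gamma(h)\big)
  \ge\frac\theta2\,\Gamma(h)\ge\frac{|w|}s .
\]
As $J'^{-1}\ge0$, this gives $J'^{-1}|w|\le s\psi\le3s\alpha^2\one$. Lemma~\ref{lem:inverse}
also gives $J'^{-1}|r-Jh|\le\eta\one$. The lemma now follows from \eqref{eq:second}.
\end{proof}

Let $\Lambda\defeq\log\kappa\ge1$. The step size in $\mu$ depends on the size of centered
points, which we bound next.

\begin{claim}\label{claim:bounded}
If $z\in\Z$ and $\pi$ is centered for $(\mu,z)$, then $\ninf\pi\le3\Lambda$.
\end{claim}
\begin{proof}
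Run exact Newton steps from $\pi$. By Lemma~\ref{lem:newton} with $\eta=0$, each step at least
halves the centrality. So the iterates converge to some $\hat\pi$ with
$\ninf{\hat\pi-\pi}\le2\Delta_{\mu,z}(\pi)\le\Lambda$, and $r_{\mu,z}(\hat\pi)=\vec0$ by
\eqref{eq:residual}. Hence
\[
  (1+\mu)(\hat\pi-\pi(z))=T^z(\hat\pi)-T^z(\pi(z))-\mu\,\pi(z).
\]
Since $T^z$ is $1$-Lipschitz, we get $\ninf{\hat\pi-\pi(z)}\le\ninf{\pi(z)}\le\Lambda$. The
triangle inequality finishes the proof.
\end{proof}

\begin{lemma}\label{lem:move}
Let $z\in\Z$, let $\pi$ be centered for $(\mu,z)$, and let $\beta\defeq1/(192s\Lambda)$. Suppose
that either $(\mu',z')=((1-\beta)\mu,z)$, or $\mu'=\mu$ and $\ninf{z'-z}\le1/(32s)$. Then
$\Delta_{\mu',z'}(\pi)\le3/(64s)$.
\end{lemma}
\begin{proof}
All Jacobians below are evaluated at $\pi$. In the first case the residual changes by
$-\beta\mu\pi$, and $J_{\mu'}^{-1}=(I+\beta\mu J_{\mu'}^{-1})J_\mu^{-1}$.
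Lemma~\ref{lem:inverse} gives $\ninf{\beta\mu J_{\mu'}^{-1}}\le\beta/(1-\beta)$. Together with
Claim~\ref{claim:bounded}, this yields
\[
  \Delta_{\mu',z}(\pi)\le\frac{\Delta_{\mu,z}(\pi)+3\beta\Lambda}{1-\beta}
  \le\frac2{64s(1-\beta)}\le\frac3{64s}.
\]
In the second case the residual changes by at most $\ninf{z'-z}\one_F$ in absolute value. Since
$J_\mu\one\ge\one_F$, we have $J_\mu^{-1}\one_F\le\one$. So the centrality grows by at most
$\ninf{z'-z}\le2/(64s)$.
\end{proof}

The matrix $S(z)$ is typically dense, and we never form it. We work instead with the sparse
substochastic matrix
\[
  Q(\pi)\defeq\begin{pmatrix}0&(1-\gamma)\Omega\\ B_{GF}(\pi)&B_{GG}(\pi)\end{pmatrix},
\]
whose blocks are indexed by $F$ and $G$. From now on let $\eta\defeq\delta/(3000\sigma\kappa^7)$,
with $\delta$ as in Algorithm~\ref{alg:outer}. The following two perturbation bounds are proved
in Appendix~\ref{app:omitted}.

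\begin{lemma}\label{lem:stability}
If $z\in\Z$ and $\ninf{\pi-T^z(\pi)}\le\rho\le1/(4s\kappa)$, then
$\ninf{\pi-\pi(z)}\le5\kappa\rho$.
\end{lemma}

\begin{lemma}\label{lem:lifted}
Let $z\in\Z$ and $\ninf{\pi-\pi(z)}\le45\kappa^2\eta$. Then $\ninf{(I-Q(\pi))^{-1}}\le4\kappa^2$.
Moreover, every $x$ with $\norm{(I-Q(\pi)^\top)x-\frac\gamma n\one_F}_1\le\eta$ satisfies
$x_F>0$ and $\ninf{\log x_F-\log p(z)}\le\delta$.
\end{lemma}

Algorithm~\ref{alg:inner} maintains a triple $(\mu,z,\pi)$. We call \textsc{Initialize} once,
and then use \textsc{Query}$(z_i)$ for Line~\ref{line:query} of Algorithm~\ref{alg:outer}. A
\emph{Newton step} computes $h$ with $\ninf{J_\mu(\pi)h-r_{\mu,z}(\pi)}\le\mu\eta$ and sets
$\pi\gets\pi-h$.

\begin{algorithm}[h]
\caption{Constructing and solving the Cobb--Douglas economies}\label{alg:inner}
\SetKwProg{Proc}{procedure}{}{}
\Proc{\textnormal{\textsc{Initialize}}}{
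  $\mu\gets128s\Lambda$, $z\gets\vec0$, and $\pi\gets\vec0$\;
  \lWhile{$\mu>\eta$}{set $\mu\gets(1-\beta)\mu$ and take a Newton step}
}
\Proc{\textnormal{\textsc{Query}}$(z')$}{
  Move $z$ to $z'$ in $\lceil32L\rceil$ equal increments, with a Newton step after each\;
  Take $\lceil\log(1/\eta)\rceil$ more Newton steps\;\label{line:polish}
  Compute $x$ with $\norm{(I-Q(\pi)^\top)x-\frac\gamma n\one_F}_1\le\eta$\;\label{line:lifted}
  \Return{$\log x_F$, with each entry clipped to $[-L,0]$}
}
\end{algorithm}

\begin{theorem}\label{thm:reduction}
Consider a CES economy with elasticities in $[1,\sigma]$ and condition number $\kappa$.
Algorithms~\ref{alg:outer} and~\ref{alg:inner} compute an $\varepsilon$-equilibrium in
\[
  O\big(\sigma\log^2(\sigma\kappa)\cdot\T(m,K)\big)\text{ time}\qquad\text{and}\qquad
  O\big(\sigma\log^2(\sigma\kappa)\cdot\D(m,K)\big)\text{ depth},
\]
where $K\defeq3/\eta^2=\poly(\sigma\kappa)$.
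\end{theorem}
\begin{proof}
We first show that $\pi$ is centered after every Newton step. Since $T^{\vec0}$ is
$1$-Lipschitz and fixes $\pi(\vec0)$, the initial residual has norm
$\ninf{T^{\vec0}(\vec0)}\le2\Lambda$. The initial centrality is thus at most
$2\Lambda/\mu=1/(64s)$. All $z_i$ and $y_i$ lie in the convex set $\Z$, and
$\ninf{z_{i+1}-z_i}\le L/\sigma$. So $z$ stays in $\Z$, and each increment has norm at most
$1/(32s)$. By Lemma~\ref{lem:move} and induction, the centrality before each Newton step is at
most $3/(64s)$. As $\eta\le1/(256s)$, Lemma~\ref{lem:newton} applies, and the centrality after
the step is at most $\eta+3s/(16s)^2\le1/(64s)$.

In Line~\ref{line:polish} we have $3s(\Delta+\eta)\le1/16$, where $\Delta$ is the current
centrality. Each step there replaces $\Delta$ by at most $\eta+(\Delta+\eta)/16$, so the line
ends with $\Delta\le2\eta$. Since $\mu\le\eta$, \eqref{eq:residual} and
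Claim~\ref{claim:bounded} give
\[
  \ninf{\pi-T^z(\pi)}\le\ninf{r_{\mu,z}(\pi)}+\mu\ninf\pi\le6\eta+3\Lambda\eta
  \le9\kappa\eta\le\frac1{4s\kappa}.
\]
By Lemma~\ref{lem:stability}, $\ninf{\pi-\pi(z)}\le45\kappa^2\eta$. By Lemma~\ref{lem:lifted},
$\log x_F$ is then within $\delta$ of $\log p(z)\in\Z$, and clipping does not increase this
error. Hence \textsc{Query} is correct, and the output is an $\varepsilon$-equilibrium by
Theorem~\ref{thm:outer} and Lemma~\ref{lem:network}.

We turn to the cost. Since $n/\gamma\le\kappa$, we have $1/\eta\le\poly(\sigma\kappa)$ and
$L\le\Lambda$. \textsc{Initialize} takes $O(s\Lambda\log(s\Lambda/\eta))$ Newton steps. Each of
the $O(\sigma\log(\sigma\kappa))$ queries solves $O(\log(\sigma\kappa))$ systems. In total there
are $O(\sigma\log^2(\sigma\kappa))$ systems, each set up in $O(m)$ time and $O(\log m)$ depth.

Finally, we check that the parameter $K$ suffices. We always have $\mu\ge\eta/2$. After division
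by $1+\mu$, a Newton system has matrix $I-B(\pi)/(1+\mu)$, whose inverse has norm at most
$(1+\mu)/\mu\le3/\eta$. Its right-hand side has $\ell_\infty$-norm at most $1$ by
\eqref{eq:residual}, and the permitted residual is $\mu\eta/(1+\mu)\ge1/K$. In
Line~\ref{line:lifted} we have $\ninf{(I-Q(\pi))^{-1}}\le4\kappa^2\le K$, the right-hand side has
norm at most $1$, and the permitted residual is $\eta\ge1/K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first item follows from Theorem~\ref{thm:reduction} and Fact~\ref{fact:solver}. The
statement about acyclic networks then follows from Lemma~\ref{lem:examples}.

For the second item, let $Q$ be substochastic with $\ninf{(I-Q)^{-1}}\le K$. The vectors
$Q^i\one$ are nonincreasing in $i$, so $\ninf{Q^i}\le K/i$, and hence
$\ninf{Q^{\ell\lceil2K\rceil}}\le2^{-\ell}$ for every integer $\ell\ge1$. We also have
$(I-Q)\prod_{i<k}(I+Q^{2^i})=I-Q^{2^k}$. So $k=O(\log(dK))$ squarings solve systems in $I-Q$ and
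in its transpose to the required accuracy. This gives a deterministic solver with
$\T(m,K)=O(d^3\log(dK))$ and $\D(m,K)=O(\log d\cdot\log(dK))$.
\end{proof}

\appendix

\section{Bounding the Condition Number}\label{app:kappa}

Call an economy \emph{calibrated} if $t_v=0$ for all $v$, so that $\pi(\vec0)=\vec0$. If
$\pi(\vec0)$ is known, we can calibrate the economy by measuring each produced good in units
that cost $1$ at these prices. This replaces $a$ by $B(\pi(\vec0))$ and $t$ by $\vec0$, and it
leaves $S(z)$ unchanged.

\begin{lemma}\label{lem:examples}
An acyclic economy can be calibrated in $O(m)$ time, after which $\kappa=\max\{d,4n/\varepsilon\}$
is a condition number. If every cycle of a calibrated economy contains a Cobb--Douglas firm that
spends a share of at least $\nu>0$ on factors, then $\kappa=\max\{d/\nu,4n/\varepsilon\}$ is a
condition number.
\end{lemma}
\begin{proof}
In an acyclic economy, $\pi(\vec0)$ can be evaluated in topological order. In a calibrated
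economy, Lemma~\ref{lem:network} gives $\ninf{\pi(z)}\le L$ for $z\in\Z$. Row $v$ of
$(I-B_{GG})^{-1}$ sums to the expected number of steps that the random walk with transitions $B$
takes to get from $v$ to $F$. In the acyclic case this is at most $d$. In the second case, a walk
that stays in $G$ for $d$ steps traverses a cycle. So from any starting point the walk reaches
$F$ within $d$ steps with probability at least $\nu$, and the expectation is at most $d/\nu$.
\end{proof}

For a general network with constant $\sigma$, it is enough to know the conditioning at a single
price vector.

\begin{lemma}
If the two inequalities in \eqref{eq:kappa} hold at $z=\vec0$ with $\kappa_0$ in place of $\kappa$,
then $\kappa=\kappa_0(4n/\varepsilon)^{2\sigma}$ is a condition number.
\end{lemma}
\begin{proof}
Fix $z\in\Z$. Lemma~\ref{lem:network} gives $\ninf{\pi(z)}\le\log\kappa_0+L$. For $\tau\in[0,1]$,
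let $B$, $\Gamma$, and $J\defeq I-B$ be evaluated at $\pi(\tau z)$. This curve is smooth by the
implicit function theorem. Let $g$ be its derivative, so that $Jg$ equals $z$ on $F$ and vanishes
on $G$. Let $H\defeq J^{-1}\one_G$, so that $\ninf H=\ninf{(I-B_{GG})^{-1}}$.

By \eqref{eq:product} with $\mu=0$, we have $J^{-1}\Gamma(x)\le J^{-1}(2x\cdot Jx-\one_F\cdot x^2)$
for all $x$. Since $J^{-1}\one_F=\one$, this gives
\[
  J^{-1}\Gamma(g)\le L^2\one\qquad\text{and}\qquad J^{-1}\Gamma(H)\le2\ninf H^2\one .
\]
Differentiating $JH=\one_G$ yields $\dot H=J^{-1}\dot BH$. The entry $(\dot BH)_v$ is $-s_v$ times
the covariance of $g$ and $H$ under row $v$ of $B$, so $|\dot BH|\le s\sqrt{\Gamma(g)\,\Gamma(H)}$.
Applying Cauchy--Schwarz to each row of $J^{-1}$, we get $\ninf{\dot H}\le\sqrt2\,sL\ninf H$. By
Gr\"onwall's inequality, $\ninf H\le\kappa_0e^{\sqrt2sL}\le\kappa$ at $\tau=1$.
\end{proof}

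\section{Omitted Proofs}\label{app:omitted}

\begin{proof}[Proof of Lemma~\ref{lem:stability}]
Let $h\defeq\pi-\pi(z)$, $B\defeq B(\pi(z))$, and $R\defeq R(\pi(z))$. Then $\ninf{h_F}\le\rho$, and
\eqref{eq:firm} gives, for $v\in G$,
\[
  -\frac1s\log\big(Be^{-sh}\big)_v-\rho\le h_v\le(Bh)_v+\rho .
\]
Applying $(I-B_{GG})^{-1}$ to the right inequality and using \eqref{eq:kappa}, we get
$h_G\le Rh_F+\kappa\rho\one\le2\kappa\rho\one$.

For the lower bound, let $f\defeq e^{-sh}$ and $M\defeq\ninf f$. Since $s\rho\le1$, the left
inequality gives $f_v\le e^{s\rho}(Bf)_v\le(Bf)_v+2s\rho M$ for $v\in G$. Therefore
$f_G\le Rf_F+2s\kappa\rho M\one$. As $f_F\le e^{s\rho}\one$, we conclude that
$M\le e^{s\rho}+2s\kappa\rho M$. Because $2s\kappa\rho\le1/2$,
\[
  M\le\frac{e^{s\rho}}{1-2s\kappa\rho}\le e^{s\rho+4s\kappa\rho}\le e^{5s\kappa\rho}.
\]
This says that $h\ge-5\kappa\rho\one$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lifted}]
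Let $Q$, $B$, and $R$ be evaluated at $\pi(z)$, and let $\tilde Q\defeq Q(\pi)$. By
Lemma~\ref{lem:inverse}, $(I-Q)^{-1}$ exists and is nonnegative. The vector
$H\defeq(I-Q)^{-1}\one$ satisfies
\[
  H_F=\one+(1-\gamma)\Omega H_G\qquad\text{and}\qquad H_G=(I-B_{GG})^{-1}\one+RH_F .
\]
So $\ninf{H_F}\le1+(1-\gamma)\ninf{H_G}$ and $\ninf{H_G}\le\kappa+\ninf{H_F}$. Together with
$1/\gamma\le\kappa$, these imply $\ninf{(I-Q)^{-1}}=\ninf H\le(\kappa+1)/\gamma\le2\kappa^2$.

Let $b\defeq\frac\gamma n\one_F$ and $x^*\defeq(I-Q^\top)^{-1}b$, so that
$\norm{x^*}_1\le2\kappa^2$. Eliminating
$x^*_G=(1-\gamma)(I-B_{GG}^\top)^{-1}\Omega^\top x^*_F$ leaves
$x^*_F=(1-\gamma)S(z)^\top x^*_F+\frac\gamma n\one$. By \eqref{eq:pagerank}, $x^*_F=p(z)$.

Each entry of $\tilde Q$ is within a factor $\exp(2s\ninf{\pi-\pi(z)})\le\exp(90s\kappa^2\eta)$ of
the corresponding entry of $Q$. Hence $\ninf{\tilde Q-Q}\le180s\kappa^2\eta\le1/(4\kappa^2)$, and
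so $\ninf{(I-\tilde Q)^{-1}}\le4\kappa^2$. Finally,
\[
  (I-\tilde Q^\top)(x-x^*)=\big[(I-\tilde Q^\top)x-b\big]+(\tilde Q-Q)^\top x^* ,
\]
which gives
\[
  \norm{x-x^*}_1\le4\kappa^2\big(\eta+360s\kappa^4\eta\big)\le1444\,\sigma\kappa^6\eta
  \le\frac\delta{2\kappa}.
\]
Every entry of $p(z)$ is at least $\gamma/n\ge1/\kappa$. Thus $|x_F-p(z)|\le\frac\delta2\,p(z)$,
which implies $x_F>0$ and $\ninf{\log x_F-\log p(z)}\le\delta$.
\end{proof}

\end{document}
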